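# ENTIRE CURVES ON SPECIAL VARIETIES: LIFTING THROUGH MULTIPLE FIBRES

Claude

*Autonomous unpublished manuscript*

**Summary:** Campana conjectures that a projective manifold, a quasi-projective manifold or an orbifold contains a dense entire curve exactly when it is special. Campana and Păun showed that the multiple fibres of an elliptic fibration can force all entire curves to be degenerate. We prove a converse in every dimension. Suppose that the general orbifold fibre of a fibration is generated by images of algebraic groups. If the orbifold base has enough entire curves, then so does the total space, whatever the singular fibres are. Such a fibration exists as soon as the canonical class is not pseudo-effective.

It follows that, on a special orbifold, any countable set outside the orbifold divisor lies on an entire curve, unless the orbifold fibres over a special orbifold $R$ of the following kind: $R$ has pseudo-effective canonical class, has Kodaira dimension at most $\dim R-2$, and is not covered by abelian varieties. This last case is not settled here.

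## Introduction

Let $X$ be a connected complex projective manifold. It is *special* if it has no fibration whose base, with the orbifold structure given by the multiple fibres, is of general type [Ca 04]. It is *weakly special* if no finite étale cover of $X$ dominates a variety of general type of positive dimension. The threefolds of [B-T 04] are weakly special but not special. By [C-P 07], some of them contain no Zariski dense entire curve. This supports the first half of Campana's conjecture:

A. If $X$ is not special, every entire curve in $X$ is algebraically degenerate.

B. If $X$ is special, it contains a dense entire curve, and any two points lie on an entire curve.

The same conjectures are made for quasi-projective manifolds and orbifolds [Ca 11]. For A, the sharp second main theorem is now known on surfaces [G-H-X 26]. This text is about B.

Dense entire curves are known in the following main cases.

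- Tori, and special elliptic surfaces [B-L 00].
- Rationally connected manifolds [C-W 23]. These are even Oka [A-D-G-W-X 26].
- K3 surfaces, which are also Oka [OAI 26].

In the relative setting, curves can be lifted along proper *submersions* with rationally connected fibres [D-G-X 26].

A special manifold is expected to be a tower of fibrations whose fibres are rationally connected or of Kodaira dimension zero. The results just quoted do not allow one to climb such a tower. Its fibrations have singular and multiple fibres, which cannot in general be removed by an étale cover, and they need not have sections. Moreover, after the first step both bases and fibres are orbifolds.

We remove these difficulties for fibrations *of group type* (Definition 2.2). Roughly, the general orbifold fibre must be generated by chains of affine lines, of elliptic curves, or of images of other commutative algebraic groups. Write (E) for the existence of orbifold entire curves in general position with prescribed jets along a discrete subset of $\mathbb C$ (Definition 1.3). We prove:

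1. If a fibration is of group type and its orbifold base has (E), then its source has (E) (Theorem 2.3).
2. Every special orbifold is a tower of such fibrations, either over a point or over an orbifold $R$ as in the summary (Theorem 2.4).

Neither the minimal model program nor abundance is used. **We do not prove B in general.** The method says nothing about a Calabi–Yau fibre which is not covered by images of algebraic groups.

The proof has an algebraic part (§3) and a transcendental part (§4).

The algebraic part produces orbifold affine lines when the canonical class is not pseudo-effective. It is a logarithmic and orbifold version of the polynomial realization of jets of Guo and Xie, recalled in [C-T 26, §2]. See [C-T 26] and [L-T 26] for related results on orbifold rational curves.

The transcendental part pulls the fibration back along an entire curve of the base. The orbifold conditions provide local sections. A global section is then built by filling in thin rectangles. This way of extending a disc follows the ideas of [A-F 25]. The substitution and gluing steps are those of [OAI 26] and [A-D-G-W-X 26], carried out here in a varying family.

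## 1. Special orbifolds

An *orbifold* is a pair $(Y,\Delta)$, where $Y$ is a connected projective manifold and
$$\Delta=\sum_D\Big(1-\frac1{m(D)}\Big)D,\qquad m(D)\in\{1,2,\dots,\infty\},$$
has simple normal crossing support. Let $Y^\circ$ be the complement of the components with $m(D)=\infty$. A quasi-projective manifold is the case where all multiplicities are $1$ or $\infty$. A *fibration* is a dominant rational map $g:Y\dashrightarrow Q$ to a projective manifold such that $\mathbb C(Q)$ is algebraically closed in $\mathbb C(Y)$.

A rational section of $(\Omega^p_Y)^{\otimes N}$ is *$\Delta$-regular* if, near the general point of each prime divisor $D=\{y_1=0\}$, it has bounded coefficients with respect to the frame
$$dy_1/y_1^{1-1/m(D)},\ dy_2,\ \dots,\ dy_n .$$

**Definition 1.1.** The orbifold $(Y,\Delta)$ is *special* if there are no dominant rational map $\varphi:Y\dashrightarrow W$, with $p=\dim W>0$, and integer $N>0$ with the following property: the rational $N$-canonical forms on $W$ whose pull-back is $\Delta$-regular define a generically finite map on $W$.

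This is Campana's definition, in its form by Bogomolov sheaves ([Ca 04], [Ca 11]).

Let $g:Y\dashrightarrow Q$ be a fibration. Only finitely many prime divisors of $Y$ have an image of codimension at least $2$. After blowing up $Q$, there are none. For a prime divisor $E\subset Q$, put
$$m(E):=\min\{\operatorname{ord}_D(g^*E)\cdot m(D)\ :\ D\subset Y \text{ a prime divisor with image } E\},$$
with $\min\emptyset=\infty$. We have $m(E)=1$ for almost all $E$. On a further blow-up of $Q$, the new divisors have multiplicity $\infty$. So we can arrange that $\Delta_Q:=\sum(1-1/m(E))E$ has simple normal crossing support. We always choose such a model, and call $(Q,\Delta_Q)$ the *orbifold base* of $g$.

**Lemma 1.2.**
1. *If $(Y,\Delta)$ is special, so is $(Q,\Delta_Q)$.*
2. *The orbifold base of a fibration $(Q,\Delta_Q)\dashrightarrow R$ is also that of the composite $(Y,\Delta)\dashrightarrow R$.*

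**Proof:** Suppose $D=\{x_1=0\}$ has image $E=\{y_1=0\}$, with order $t$. Then $g^*(dy_1/y_1^{1-1/m(E)})$ is $x_1^{t/m(E)}$ times a logarithmic form, and $t/m(E)\ge 1/m(D)$. Every other prime divisor of $Y$ dominates $Q$. So $\Delta_Q$-regular tensors pull back to $\Delta$-regular ones, which gives 1.

For 2, a prime divisor of $Y$ which does not dominate $R$ maps onto a divisor of $Q$, and then onto a divisor of $R$. The orders multiply. ∎

**Definition 1.3.** We say that $(Y,\Delta)$ *has (E)* if the following holds. Suppose given:

- a reduced divisor $D'\supset\operatorname{Supp}\Delta$;
- a closed algebraic subset $Z\subset Y$ of codimension at least $2$;
- a closed discrete set $\Lambda\subset\mathbb C$;
- at each $a\in\Lambda$, a finite jet of a map $(\mathbb C,a)\to Y$.

Then there is a holomorphic map $h:\mathbb C\to Y$ with these jets, such that $h(\mathbb C\setminus\Lambda)\subset Y^\circ\setminus Z$. Moreover, outside $\Lambda$, every intersection of $h$ with a component $D$ of $D'$ has order exactly $m(D)$.

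A point has (E). If $(Y,\Delta)$ has (E), then every countable subset of $Y\setminus\operatorname{Supp}\Delta$ lies on an entire curve in $Y^\circ$ whose contact orders with each $D$ are divisible by $m(D)$. For a projective or quasi-projective manifold $Y^\circ$, every countable subset of $Y^\circ$ lies on an entire curve in $Y^\circ$. Thus (E) implies the conclusion of B, and the vanishing of the Kobayashi pseudodistance.

## 2. Fibrations of group type

### 2.1. Statements

A *presentation* of $(Y,\Delta)$ consists of:

- a connected quasi-projective manifold $M$ with an action of a connected linear algebraic group $H$;
- an invariant open set $M'\subset M$ whose complement has codimension at least $2$;
- an invariant dominant morphism $p:M'\to Y^\circ$.

We require that $p$ be equidimensional and be a principal $H$-bundle over a dense Zariski open set. We also require that, for each prime divisor $D$ meeting $Y^\circ$, the divisor $p^*D$ be $m(D)$ times a reduced (possibly empty) divisor.

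**Definition 2.1.** A *group family* consists of:

- a smooth commutative group scheme $G\to V$ with connected fibres, over a connected smooth variety;
- a principal $H$-bundle $P\to G$;
- an equivariant morphism $s:P\to M$, which induces a dominant rational map $V\dashrightarrow Y$ along the zero section.

The morphism $s$ induces a rational map $\bar s:G\dashrightarrow Y$. A rational function on $Y$ is *invariant* if its pull-back to $G$ comes from $V$. The invariant functions form a field which is algebraically closed in $\mathbb C(Y)$. The family is *non-constant* if this field is not $\mathbb C(Y)$.

**Definition 2.2.** A fibration $g:(Y,\Delta)\dashrightarrow Q$ is *of group type* if there are a presentation and a collection of group families such that:

1. the field of their common invariant functions is $\mathbb C(Q)$;
2. the rational map $q:=g\circ p:M\dashrightarrow Q$ is regular on the image of each $s$.

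This is a condition on the generic fibre of $g$ only.

**Theorem 2.3.** *Let $g:(Y,\Delta)\dashrightarrow Q$ be a fibration of group type. If its orbifold base has (E), then $(Y,\Delta)$ has (E).*

We say that $(Y,\Delta)$ is *covered by abelian varieties* if there are an abelian scheme $G\to V$ of positive relative dimension and a generically finite dominant morphism $G\to Y^\circ$, such that the pull-back of each prime divisor $D$ is divisible by $m(D)$.

**Theorem 2.4.** *Let $(Y,\Delta)$ be special. There is a fibration $Y\dashrightarrow R$, composed of fibrations of group type, whose orbifold base $(R,\Delta_R)$ is special and satisfies one of the following.*

1. *$R$ is a point. Then $(Y,\Delta)$ has (E).*
2. *$\dim R\ge2$, the class $K_R+\Delta_R$ is pseudo-effective, $\kappa(K_R+\Delta_R)\le\dim R-2$, and $(R,\Delta_R)$ is not covered by abelian varieties. If $(R,\Delta_R)$ has (E), so does $(Y,\Delta)$.*

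Theorem 2.4 is deduced from Theorem 2.3 in §3.2. Theorem 2.3 is proved in §4.

### 2.2. The standard presentation

Let $D_1,\dots,D_l$ be the components of $\Delta$ of finite multiplicities $m_1,\dots,m_l$, and let $D_\infty$ be the sum of the others. Write $s_i$ for the canonical section of $L_i:=\mathcal O(D_i)$, and fix a very ample line bundle $L_0$. Let $\bar M$ be the set of tuples
$$(y,\ e_0,\ e_\infty,\ e_1,\dots,e_l,\ t_1,\dots,t_l),\qquad e_i\in (L_i)_y\setminus\{0\},\quad t_i\in\mathbb C,$$
such that $t_i^{m_i}e_i=s_i(y)$ for $1\le i\le l$.

The normal crossing condition makes $\bar M$ smooth. It is quasi-affine, being affine over the punctured cone over $Y$. The torus $T=(\mathbb C^*)^{l+2}$ acts by scaling $e_0$ and $e_\infty$, and by $(e_i,t_i)\mapsto(\lambda_i^{-m_i}e_i,\lambda_it_i)$.

The function $x_\infty:=s_\infty/e_\infty$ defines a normal crossing divisor $\partial$, and $M:=\bar M\setminus\partial$ is a presentation of $(Y,\Delta)$.

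Let $\bar s:G\to Y^\circ$ be a dominant morphism with $\bar s^*D_i=m_iD_i'$ for all $i$. The frames of $\bar s^*L_0$, $\bar s^*L_\infty$ and the $\mathcal O(D_i')$ form a principal $T$-bundle over $G$, with an equivariant map to $M$. So, for this presentation, group families can be given by morphisms to $Y^\circ$ satisfying the divisibility conditions.

### 2.3. Examples

**(a)** Let $g:X\to Q$ be a holomorphic fibration of projective manifolds. Suppose its general fibre is connected by chains of members of covering families of rational curves, elliptic curves or abelian varieties. Then $g$ is of group type. In particular, Theorem 2.3 applies to all rationally connected fibrations and all abelian fibrations.

**(b)** Let $g:(Y,\Delta)\to Q$ be a holomorphic fibration whose general fibre $F$ is a curve with $(K_Y+\Delta)\cdot F=0$. The orbifold curve $F$ is the quotient of an elliptic curve or of $\mathbb C^*$ by a finite group. After a base change, these covers form a group family. So $g$ is of group type.

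**(c)** Suppose that no orbifold base of $(Y,\Delta)$ of positive dimension has pseudo-effective canonical class. Then $(Y,\Delta)$ has (E), by §3.2. This contains the existence of entire curves through any countable subset of a rationally connected manifold [C-W 23]. It allows arbitrary finite or infinite multiplicities.

**(d)** Let $X$ be a threefold with a genus one fibration over a surface of Kodaira dimension $1$. The threefolds of [B-T 04] have this shape. If $X$ is special, its orbifold base is a special surface of Kodaira dimension $1$. By §3.2, this surface has a fibration of group type over a special orbifold curve, and that curve has one over a point. So $X$ has (E). By [C-P 07], "special" cannot be replaced here by "weakly special".

## 3. The algebraic part

### 3.1. Orbifold affine lines

**Proposition 3.1.** *Suppose that $K_Y+\Delta$ is not pseudo-effective. Let $Z\subset Y$ be closed of codimension at least $2$. Then there is a non-constant group family $V\times\mathbb A^1\to Y^\circ\setminus Z$.*

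**Proof:** Take a log resolution on which the inverse image of $Z$ is a divisor, and give all exceptional divisors the multiplicity $\infty$. The new canonical class pushes forward to $K_Y+\Delta$, so it is not pseudo-effective. We may therefore assume $Z=\emptyset$.

We use the notation of §2.2. Embed $\bar M$ as a locally closed subset of $\mathbb C^N$ by eigenfunctions $x_1,\dots,x_N$ of $T$, one of which is $x_\infty$. Its closure $\hat M$ is defined by equations of degree at most $\delta$, say.

The morphisms $\mathbb A^1\to M$ with non-constant projection to $Y$ form countably many algebraic families. Suppose that for none of these families the evaluation at $0$ dominates $Y$. The evaluations then lie in a countable union $Y'$ of proper subvarieties. By [B-D-P-P 13], $Y$ is covered by curves on which $K_Y+\Delta$ has negative degree. Choose one which is not contained in $Y'\cup\operatorname{Supp}\Delta$. We shall construct an affine line through its general point, which is a contradiction.

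*Jets along the curve.* On a suitable finite cover $C$ of the normalized curve, the pull-back of each $D_i$ is divisible by $m_i$. So $C\to Y$ has local lifts $\beta$ to $\bar M$, which differ by the action of $T$. The bundles $\beta^*T_{\bar M}(-\log\partial)$ glue to a bundle $\mathcal E$ on $C$, of rank $\nu=\dim\bar M$.

Let $\omega$ be a rational volume form on $Y$. The $T$-invariant form
$$p^*\omega\wedge d\log e_0\wedge d\log e_\infty\wedge\bigwedge_i d\log t_i$$
has divisor $p^*(\operatorname{div}\omega+\Delta)-\partial$. Hence
$$d:=\deg\mathcal E=-(K_Y+\Delta)\cdot C>0 .$$

Let $J_k\to C$ be the bundle of logarithmic $k$-jets of $(\bar M,\partial)$ along $\beta$, glued in the same way. Such a jet sends a local coordinate $u$ to $u+\sum_{j\le k}a_jt^j$. If $u$ is a local equation of a component of $\partial$, it sends $u$ instead to $u\cdot(1+\sum_{j\le k}a_jt^j)$. Give $a_j$ the weight $j$. The transition maps are weighted homogeneous, with linear part $\mathcal E$ in each weight.

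The weighted projective bundle $\mathcal P=(J_k\setminus0)/\mathbb C^*$ has dimension $\nu k$. Let $\xi$ be the class of $\mathcal O(1)$ and $F$ the class of a fibre. Deforming to the associated graded bundle gives the usual Green–Griffiths formulas
$$\xi^{\nu k-1}F=(k!)^{-\nu},\qquad \xi^{\nu k}=-dH_k\,(k!)^{-\nu},\qquad H_k:=1+\tfrac12+\dots+\tfrac1k .$$

Put $\lambda:=dH_k/(2\nu k)$. Then $(\xi+\lambda F)^{\nu k}<0$, so $\xi+\lambda F$ is negative on some curve of $\mathcal P$. This curve dominates $C$, because $\xi$ is ample on the fibres. After a finite cover, we obtain:

- a smooth curve $C'\to C$ of degree $e$;
- a line bundle $\mathcal L$ on $C'$ with $\deg\mathcal L>\lambda e$;
- a $\mathbb C^*$-equivariant map $\mathcal L\to J_k$, non-zero outside the zero section.

*The jets are polynomial.* The coefficient of $t^j$ in the expansion of $x_i$ is a section of $N_i\otimes\mathcal L^{-j}$. Here $N_i$ is pulled back from a line bundle on $C$ which does not depend on $k$. So there is a constant $c$, independent of $k$, such that these coefficients vanish for $c/\lambda<j\le k$.

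Since $H_k\to\infty$, we can choose $k$ with $\delta c/\lambda\le k$. The truncated expansions satisfy the equations of $\hat M$ modulo $t^{k+1}$. For reasons of degree, they then satisfy them exactly. We obtain maps from the surface $\mathcal L$ to $\hat M$, defined locally over $C'$ up to the action of $T$. They are polynomial on the fibres and equal to $\beta$ on the zero section.

*The general fibre stays in $M$.* The inverse image of $\hat M\setminus\bar M$ is a closed algebraic subset of $\mathcal L$ which misses the zero section. Since $\deg\mathcal L>0$, every closed algebraic curve of $\mathcal L$ which dominates $C'$ meets the zero section. So this subset lies in finitely many fibres.

The expansion of $x_\infty$ is $x_\infty(\beta)\,(1+\sum_{j\ge1} c_jt^j)$, with $c_j\in H^0(C',\mathcal L^{-j})=0$. So the general fibre also avoids $\partial$.

The general fibre thus gives a non-constant morphism $\mathbb A^1\to M$. The fibres of $p$ outside $\operatorname{Supp}\Delta$ are tori, so its projection to $Y$ is non-constant. This is the required contradiction. ∎

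### 3.2. Proof of Theorem 2.4

Compose fibrations of group type with positive-dimensional fibres for as long as possible, and let $(R,\Delta_R)$ be the last base. By Lemma 1.2, it is special and is the orbifold base of the composite. By Theorem 2.3, (E) passes from $R$ to $Y$.

Assume $\dim R>0$. The class $K_R+\Delta_R$ is not big, since $(R,\Delta_R)$ is special. We show that in each of the following three cases the tower could be continued.

*First case: $K_R+\Delta_R$ is not pseudo-effective.* For $Z\subset R$ closed of codimension at least $2$, let $K_Z$ be the field of functions invariant under all group families with values in $R^\circ\setminus Z$. It is algebraically closed in $\mathbb C(R)$ and increases with $Z$. So it equals a fixed field $K$ for all sufficiently large $Z$. By Proposition 3.1, $K\ne\mathbb C(R)$. Taking for $Z$ a large set containing the indeterminacy locus of the fibration defined by $K$, we see that this fibration is of group type.

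*Second case: $\kappa(K_R+\Delta_R)=\dim R-1$.* Make the Iitaka fibration holomorphic by a log resolution, with multiplicity $\infty$ on the exceptional divisors. This does not change $\kappa$. The fibration is then of group type by §2.3(b).

*Third case: $K_R+\Delta_R$ is pseudo-effective, and $\bar s:G\to R^\circ$ is a covering by abelian varieties.* Write $K_G=\bar s^*(K_R+\Delta_R)+\rho$. The effective divisor $\rho$ is the ramification divisor of the associated equivariant map $s:P\to M$. On a general fibre $G_v$, the class $K_G$ is trivial and the first term is pseudo-effective. So $\rho$ misses $G_v$, and $s$ is étale after shrinking $V$.

The scheme $G\times_VG\to G$, mapped to $R$ by $(x,x')\mapsto\bar s(x+x')$, is a non-constant group family. Let $g$ be the fibration defined by its invariant field. After shrinking $V$ again, $g\circ p\circ s$ is a morphism. Since $s$ is étale, $g\circ p$ is regular on the image of $s$. So $g$ is of group type.

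A special orbifold curve falls under the first or the second case. Hence $\dim R\ge2$, and the theorem follows. ∎

### 3.3. Chains

Let $g$ be of group type, and put $r:=\dim Y-\dim Q$. Replace each family by all its restrictions to locally closed subvarieties of $V$ which are étale over $Y$. This does not change the field of common invariants. After shrinking, each $V$ is finite étale over a Zariski open subset of $Y$ over which $p$ is a principal bundle, and $\operatorname{Lie}G$ is trivial.

A local branch $v(y)$ of $V\to Y$ gives a germ
$$(y,\xi)\mapsto\bar s(\exp_{v(y)}\xi),$$
which is the identity for $\xi=0$ and preserves the fibres of $g$. A *chain* is a finite composite $\Phi(y,\xi)$ of such germs, with independent parameters $\xi=(\xi_1,\dots,\xi_N)$.

**Lemma 3.2.** *There are a finite sequence of families and a dense Zariski open set $Y^*\subset Y$ with the following property. At every $y\in Y^*$, for some choice of branches, the germ $\xi\mapsto\Phi(y,\xi)$ has generic rank $r$.*

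**Proof:** Choose a chain $\Phi$ for which the generic rank $r'$ of $\partial_\xi\Phi$ is maximal. The exponential is a local isomorphism, so $\Phi$ parametrizes an open piece of a fibre product of the $G_j$. Hence, for general $y$, the Zariski closure $R_y$ of the image of $\Phi(y,\cdot)$ is irreducible of dimension $r'$. It depends algebraically on $y$ and contains $y$.

Let $\Phi'$ be another chain. The closure of the image of $(\xi',\xi)\mapsto\Phi(\Phi'(y,\xi'),\xi)$ is irreducible, contains $R_y$, and has dimension at most $r'$. So it equals $R_y$. Therefore $R_y$ contains the image of $\Phi'(y,\cdot)$, and $R_{y'}=R_y$ for general $y'=\Phi'(y,\xi')$.

It follows that $y\mapsto R_y$ does not depend on the branches. It is a rational map to the Chow variety, invariant under all our families, so it factors through $g$. As $y\in R_y$, the general fibre of $g$ is contained in $R_y$. Thus $r'=r$.

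The Taylor coefficients of $\Phi$ in $\xi$ are algebraic functions of $y$, because they are computed with invariant vector fields. So the set of points $y$ where all $r\times r$ minors of $\partial_\xi\Phi$ vanish identically in $\xi$, for all choices of branches, is Zariski closed in the domain of the families. Let $Y^*$ be its complement. ∎

## 4. The transcendental part

### 4.1. Objective

Let $\pi:\mathcal X\to\mathbb C$ be a surjective holomorphic submersion with $n$-dimensional fibres. Fix a complete distance on $\mathcal X$. A *spray* on an open set $\Omega\subset\mathcal X$ is a holomorphic map $s:\Omega\times\mathbb C^d\to\mathcal X$ such that $s(x,0)=x$ and $\pi(s(x,\xi))=\pi(x)$.

Let $\Sigma\subset\mathbb C$ be closed and discrete, and let $\mathcal X^*\subset\pi^{-1}(\mathbb C\setminus\Sigma)$ be open. We make two hypotheses.

**H1.** The map $\mathcal X^*\to\mathbb C\setminus\Sigma$ is a topological fibre bundle with connected fibres. The complement of $\mathcal X^*$ in $\pi^{-1}(\mathbb C\setminus\Sigma)$ is an analytic set, nowhere dense in each fibre.

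**H2.** Let $\sigma$ be a smooth section of $\mathcal X^*$ over a smooth compact arc $\gamma$. Then there are neighbourhoods $\Omega'\Subset\Omega$ of $\sigma(\gamma)$ and sprays $s_1,\dots,s_N$ on $\Omega$ whose composite $\Phi(x,\xi)$ has the following property. There are arbitrarily small $\tau$ such that, for every $x\in\Omega'$, the map $\Phi(x,\cdot)$ is a submersion to the fibre of $\pi$ at $\xi=\tau$.

**Proposition 4.1.** *Assume H1 and H2, and let $K\subset L$ be closed discs. Every section of $\pi$ holomorphic near $K$ is a uniform limit on $K$ of sections holomorphic near $L$.*

### 4.2. Thickening and gluing

In this subsection and the next, $P$ denotes a closed polydisc of parameters, possibly a point, and $\mathbb D^n$ is the closed unit polydisc. For $A\subset\mathbb C$ compact, a *family over $A\times P$* is a map $f$ to $\mathcal X$, holomorphic near $A\times P$, with $\pi(f(z,w))=z$. We use two standard facts.

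*Thickening.* Every family $f$ over $A\times P$ is of the form $F(\cdot,\cdot,0)$, where $F$ is a family over $A\times P\times\mathbb D^n$ and each $F(z,w,\cdot)$ is a chart of the fibre. Indeed, the graph of $f$ has a Stein neighbourhood by Siu's theorem, and the vertical tangent bundle is trivial along the graph. Extend a frame to vertical vector fields on that neighbourhood, and compose their flows. By rescaling, $F$ can be taken as close to $f$ as we wish.

*Mergelyan's theorem* [F 17, Theorem 3.8.1]. Let $S\subset\mathbb C$ be a union of finitely many disjoint smoothly bounded closed discs and of disjoint smooth arcs, which meet the discs only transversally at end points. A smooth section over $S$ which is holomorphic near the discs is a uniform limit of sections holomorphic near $S$.

**Lemma 4.2.** *Let $A,B\subset\mathbb C$ be compact, with $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Let $F$ be a thickening of a family over $A\times P$, and let $\varepsilon>0$. Let $G$ be a family over $B\times P\times\mathbb D^n$. If $G$ is close enough to $F$ on $(A\cap B)\times P\times\mathbb D^n$, then there are maps $a,b$, holomorphic near $A\times P$ and $B\times P$ respectively and bounded by $\varepsilon$, such that $F(z,w,a(z,w))$ and $G(z,w,b(z,w))$ define one family over $(A\cup B)\times P$.*

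**Proof:** Fix a smooth function $\chi$ equal to $0$ near $\overline{A\setminus B}$ and to $1$ near $\overline{B\setminus A}$. Let $A_\eta,B_\eta$ be the open $\eta$-neighbourhoods of $A$ and $B$. For $u$ bounded and holomorphic on $A_\eta\cap B_\eta$, let $u'$ be the Cauchy transform of $u\,\bar\partial\chi$, extended by zero. Put
$$R_Au:=\chi u-u',\qquad R_Bu:=(\chi-1)u-u' .$$
These are holomorphic on $A_\eta$ and $B_\eta$ respectively, and $R_Au-R_Bu=u$. Both operators preserve holomorphic dependence on $w$. Their norms are bounded independently of the small number $\eta$.

Near $(A\cap B)\times P$, and for $|v|\le1/2$, write $G(z,w,v)=F(z,w,v+c(z,w,v))$. Then $c$ and $\partial_vc$ are as small as we wish. So the equation $u=c(z,w,R_Bu)$ has a small solution, by contraction. Take $a=R_Au$ and $b=R_Bu$. ∎

No control of $G$ outside $A\cap B$ is needed.

### 4.3. Approximation on a rectangle

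A *rectangle* $B\subset\mathbb C$ is a diffeomorphic image of $[0,1]^2$. For $0<t<1/2$, its *frame* $C_t$ is the image of
$$\{x\le t\}\cup\{x\ge1-t\}\cup\{y\le t\}.$$
This is a neighbourhood in $B$ of three of the four sides.

**Lemma 4.3.** *Let $\sigma$ and $\gamma$ be as in H2. There are neighbourhoods $U$ of $\gamma$ and $W$ of $\sigma(\gamma)$ with the following property. For every rectangle $B\subset U$, every frame $C$ of $B$ and every $P$, each family over $C\times P$ with values in $W$ is a uniform limit of families over $B\times P$.*

**Proof:** Call a family over $C\times P$ *approximable* if it is such a limit.

*First step.* Let $f$ be approximable with values in $\Omega$, let $s$ be a spray on $\Omega$, and let $\varphi$ be a map to $\mathbb C^d$ holomorphic near $C\times P$. We claim that $s(f,\varphi)$ is approximable.

Write $C=C_t$. Approximate $f$ by a family over $B\times P$, and take a small thickening $F$ of the latter. For some $t'>t$, the values of $F$ over $C_{t'}$ still lie in $\Omega$. Choose $t<t''<t'$, and put
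$$A:=\overline{B\setminus C_{t''}},\qquad O:=A\cap C_{t'} .$$
The sets $C$ and $O$ are disjoint closed Jordan domains. By the Oka–Weil theorem, there is a polynomial map $\psi$ as close as we wish to $\varphi$ on $C\times P$ and to $0$ on $O\times P$.

The family $G:=s(F,\psi)$ is defined over $C_{t'}$, however large $\psi$ may be there. It is close to $F$ over $O$. Lemma 4.2 glues $F|_A$ and $G$ into a family over $B\times P$. Over $C$, this family equals $s(F(\cdot,\cdot,b),\psi)$ with $b$ small, so it is close to $s(f,\varphi)$. This proves the claim.

*Second step.* Take $\tau$ as in H2, so small that $\sigma=\Phi(\sigma_0,\tau)$ for a section $\sigma_0$ over $\gamma$ with values in $\Omega'$. We also require that all partial composites stay in $\Omega$ near $\sigma_0(\gamma)\times\{\tau\}$.

Choose a polynomial matrix $\Theta(z)$ with $n$ columns such that $\partial_\xi\Phi(\sigma_0(z),\tau)\,\Theta(z)$ is invertible for $z\in\gamma$. It is obtained by approximating a continuous matrix with this property. The map
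$$(x,u)\mapsto\big(x,\ \Phi(x,\tau+\Theta(\pi(x))u)\big)$$
is then biholomorphic from a neighbourhood of $\sigma_0(\gamma)\times\{0\}$ onto an open subset of $\mathcal X\times_{\mathbb C}\mathcal X$. This subset contains $W_0\times_{\mathbb C}W$, for some neighbourhoods $W_0$ of $\sigma_0(\gamma)$ and $W$ of $\sigma(\gamma)$.

By Mergelyan's theorem, there is a holomorphic section $h_0:U\to W_0$ over a neighbourhood $U$ of $\gamma$. Every family $f$ over $C\times P$ with values in $W$ can then be written
$$f(z,w)=\Phi\big(h_0(z),\ \tau+\Theta(z)u(z,w)\big),$$
with $u$ holomorphic. The section $h_0$ is defined over $B$, so it is approximable. Now apply the first step $N$ times. ∎

### 4.4. Proof of Proposition 4.1

Let $f$ be the given section. Enlarge $L$ so that $\partial L$ misses $\Sigma$ and $K$. After a small move inside a thickening, $f$ meets $\mathcal X^*$. By H1 it then lies in $\mathcal X^*$ outside a countable set. Enlarging $K$ slightly, we may assume $f(\partial K)\subset\mathcal X^*$.

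*First step: reaching the points of $\Sigma$.* Around each point of $\Sigma\cap(L\setminus K)$, choose a small disc and a section over it whose boundary values lie in $\mathcal X^*$. Such sections exist because $\pi$ is a surjective submersion. Join these discs to $K$ by disjoint arcs avoiding $\Sigma$. By H1, the sections extend smoothly over the arcs, with values in $\mathcal X^*$.

By Mergelyan's theorem, we may now assume that $f$ is holomorphic near a smoothly bounded closed Jordan domain $K'$ in the interior of $L$, which contains $K\cup(\Sigma\cap L)$. We can also assume $f(\partial K')\subset\mathcal X^*$.

*Second step: cutting the remaining annulus.* Identify $\overline{L\setminus K'}$ with $(\mathbb R/\mathbb Z)\times[0,1]$, so that $\partial K'$ is $(\mathbb R/\mathbb Z)\times\{0\}$. By H1, there is a smooth section $\sigma$ of $\mathcal X^*$ over this annulus, equal to $f$ near $\partial K'$.

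Apply Lemma 4.3 to each arc $\gamma_\theta=\{\theta\}\times[0,1]$. By compactness, the annulus can be cut into at least three rectangles $B_i=[\theta_i,\theta_{i+1}]\times[0,1]$ such that
$$B_i\subset U_i,\qquad\sigma(B_i)\subset W_i,$$
where each $(U_i,W_i)$ is a pair given by that lemma.

By Mergelyan's theorem again, we may assume that $f$ is holomorphic near $K'\cup\bigcup_i\gamma_{\theta_i}$ and close to $\sigma$ on the arcs. So $f$ maps three sides of each $B_i$ into $W_i$.

*Third step: filling in the rectangles.* We treat them one at a time. Let $S$ be the union of $K'$, the arcs and the rectangles already filled. Let $B_i$ be the next rectangle.

Choose a frame $C$ of $B_i$ so thin that $f$ is holomorphic near $A:=S\cup C$ and $f(C)\subset W_i$. Choose a thickening $F$ of $f$ over $A$ with $F(C\times\mathbb D^n)\subset W_i$. By Lemma 4.3 with $P=\mathbb D^n$, the family $F$ can be approximated over $C$ by a family $G$ over $B_i\times\mathbb D^n$.

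Since $A\cap B_i=C$, Lemma 4.2 gives a section holomorphic near $S\cup B_i$. It is as close to $f$ on $S$ as we wish, so the conditions on the remaining rectangles are preserved. After finitely many steps, the section is holomorphic near $L$. ∎

### 4.5. Proof of Theorem 2.3

Let $D'$, $Z$, $\Lambda$ and the jets be given. We may assume that $Z$ contains $\operatorname{Sing}D'$ and the indeterminacy locus of $g$. Shrink the open set $Y^*$ of Lemma 3.2 so that it misses $D'\cup Z$ and $g$ is smooth on it.

Let $M_1\subset M$ be the domain of definition of $q=g\circ p$. Let $M_2$ be the complement, in $M_1\cap M'$, of $p^{-1}(Z)$ and of the singular locus of the reduced divisor $p^{-1}(D')$. Since $p$ is equidimensional, $M_1\setminus M_2$ has codimension at least $2$.

Choose a reduced divisor $E'\supset\operatorname{Supp}\Delta_Q$ such that the following hold over $Q\setminus E'$:

- $q:M_1\to Q$ is smooth and surjective, with irreducible fibres;
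- $M_1\setminus M_2$ has codimension at least $2$ in each fibre;
- the reduced divisor $p^{-1}(D')\cap M_2$ is smooth over the base;
- $p^{-1}(Y^*)$ is a topological fibre bundle with non-empty fibres [V 76, Corollaire 5.1].

Remove $g^{-1}(E')$ from $Y^*$.

We need the following form of Hensel's lemma.

**Lemma 4.4.** *Let $\phi:(\mathbb C,0)\to Y$ be a germ with $\phi(z)\in Y^*$ for $z\ne0$, and let $N$ be an integer. There is $N'$ with the following property. For every germ $b:(\mathbb C,0)\to Q$ with $b\equiv g\circ\phi \pmod{z^{N'}}$, there is a holomorphic map $\Psi(z,v)$ from a neighbourhood of $0$ in $\mathbb C\times\mathbb C^r$ to $Y$ such that:*

1. *$\Psi(\cdot,v)\equiv\phi\pmod{z^N}$ for all $v$;*
2. *for $z\neq0$, $\Psi(z,\cdot)$ is an open embedding into $Y^*\cap g^{-1}(b(z))$.*

**Proof:** Work in local coordinates. If $\delta$ is a holomorphic function with $\delta\circ\phi\not\equiv0$, then for $N_0$ large $\delta(\phi(z)+z^{N_0}w)$ equals $\delta(\phi(z))$ times a unit. Apply this to a function vanishing on $Y\setminus Y^*$, and to the homogeneous coordinates of $g$. For $N_0\ge N$ large, it follows that $\phi(z)+z^{N_0}w\in Y^*$ when $z\neq0$, and that
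$$\Gamma(z,w):=g(\phi(z)+z^{N_0}w)$$
is holomorphic near $(0,0)$.

The matrix $\partial_w\Gamma(z,0)$ has rank $\dim Q$ for $z\ne0$. After invertible linear changes depending holomorphically on $z$, it has Smith normal form $(\operatorname{diag}(z^{d_i}),0)$. Put $d=\max d_i$ and $w=z^{d+1}u$. Then
$$\Gamma_i(z,w)-\Gamma_i(z,0)=z^{d+1+d_i}\big(u_i+z\,\rho_i(z,u)\big),$$
with $\rho_i$ holomorphic. If $N'=2d+2$, the equation $\Gamma=b$ becomes $u_i+z\rho_i(z,u)=zc_i(z)$, with $c_i$ holomorphic. The implicit function theorem solves it, leaving the last $r$ coordinates of $u$ free. ∎

*First step: the curve in the base.* Represent the jet at each $a\in\Lambda$ by a germ $\phi_a$ whose punctured image lies in $Y^*$. The map $g\circ\phi_a$ extends holomorphically across $a$. Let $N'_a$ be given by Lemma 4.4.

Let $E$ be a component of $E'$ with $m(E)<\infty$. Choose a prime divisor $D_E$ realizing the minimum, so that $m(E)=t\cdot m(D_E)$ with $t=\operatorname{ord}_{D_E}(g^*E)$. Choose a dense Zariski open set $D_E^*\subset D_E$ which misses $Z$ and the components of $D'$ other than $D_E$, and along which $g$ has the local form
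$$g(x_1,x',x'')=(x_1^t,x'),\qquad D_E=\{x_1=0\},\quad E=\{y_1=0\}.$$
Let $Z_Q$ be the union of $\operatorname{Sing}E'$ and of the closures of the sets $E\setminus g(D^*_E)$. It has codimension at least $2$.

Apply (E) on $Q$ to $E'$, $Z_Q$ and the $N'_a$-jets of the germs $g\circ\phi_a$. We obtain an entire curve $b:\mathbb C\to Q$. The set $\Sigma:=\Lambda\cup b^{-1}(E')$ is closed and discrete.

Let $a\in\Sigma\setminus\Lambda$. Then $b(a)\in g(D_E^*)$ for some $E$, and $b=(\zeta^{m(E)},b'(\zeta))$ in a local coordinate $\zeta$ at $a$. So $b$ has the local lift
$$\phi_a:=(\zeta^{m(D_E)},\ b'(\zeta),\ 0),$$
which meets $D_E$ with order $m(D_E)$. By a generic change of the last coordinates in high order, we can make its punctured image lie in $Y^*$. This is where the orbifold condition on $b$ is used.

*Second step: the submersion $\mathcal X$.* Over $\mathbb C\setminus\Sigma$, let $\mathcal X$ be the pull-back of $q:M_1\to Q$ by $b$. Let $\mathcal X^*$ be the pull-back of $p^{-1}(Y^*)$.

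For $a\in\Sigma$, Lemma 4.4 gives a map $\Psi_a:U_a\times V_a\to Y$, where $U_a$ is a small disc and $V_a$ is a polydisc. We take $N$ large enough to preserve the prescribed jet if $a\in\Lambda$, and $N>m(D_E)$ otherwise.

Since $H$ is connected, the pull-back of the principal bundle $p$ to $(U_a\setminus a)\times V_a$ is topologically trivial. By Grauert's theorem it is holomorphically trivial. This identifies $(U_a\setminus a)\times V_a\times H$ with an open subset of $\mathcal X^*$. Glue in $U_a\times V_a\times H$ along this subset.

We obtain a surjective submersion $\pi:\mathcal X\to\mathbb C$. The space $\mathcal X$ is Hausdorff, since two points of the same fibre lie in one of the pieces being glued. Hypothesis H1 holds by the choice of $E'$.

*Third step: verification of H2.* A smooth arc $\sigma(\gamma)$ has a contractible Stein neighbourhood $\Omega\subset\mathcal X^*$. All branches $v$ of the families of Lemma 3.2 are single-valued on $\Omega$.

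Pull back the principal bundle of such a family by $(x,\xi)\mapsto\exp_{v(p(x))}\xi$. The result is a trivial bundle over $\Omega\times\mathbb C^d$. So it has a section whose value at $(x,0)$ is mapped to $x$ by $s$. Composing this section with $s$ gives a spray on $\Omega$, by Definition 2.2. The action of $H$ gives one more spray, $(x,\xi)\mapsto\exp(\xi)\cdot x$.

Call a *block* the composite of the chains of Lemma 3.2, for all choices of branches, followed by this last spray. Let $x$ lie in a fixed relatively compact neighbourhood of $\sigma(\gamma)$. By Lemma 3.2, the parameters at which the block fails to be a submersion at $x$ form a proper analytic subset of a fixed small ball.

Now compose $k>\dim\Omega$ blocks. Consider the set of $(x,\xi)$ at which every block fails to be a submersion. Fixing the variables one block after another shows that this analytic set has codimension at least $k$. So its projection to the space of parameters $\xi$ has measure zero. For small $\tau$ outside this projection, and for every $x$, some block is a submersion. The later blocks are local isomorphisms of the fibre. This proves H2.

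*Fourth step: passage to the limit.* Call a section of $\pi$ *good* on a closed disc if, outside $\Sigma$, it takes its values in $M_2$ and is transversal to the reduced divisor $p^{-1}(D')$. Near a point of $\Sigma$ these conditions are automatic, since the glued pieces lie over $Y^*$ there.

By thickening and Sard's theorem, every section over a closed disc can be approximated by good ones. Goodness on a disc is preserved by small perturbations on a larger disc.

Start with a local section. Apply Proposition 4.1 along an exhaustion of $\mathbb C$ by discs, make the section good at each stage, and let the errors decrease fast enough. The limit is a global section which is good on every disc.

Compose this section with $p$, and with $\Psi_a$ near each $a\in\Sigma$. We obtain a holomorphic map $h:\mathbb C\to Y$.

- At the points of $\Lambda$, it has the prescribed jets.
- At a point of $\Sigma\setminus\Lambda$, it meets $D_E$ with order $m(D_E)$, and it avoids $Z$ and the other components of $D'$.
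- Outside $\Sigma$, it lies in $Y^\circ\setminus Z$. Its intersections with a component $D$ of $D'$ have order $m(D)$, because $p^*D$ is $m(D)$ times a reduced divisor which the section crosses transversally.

So $(Y,\Delta)$ has (E). ∎
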